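\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=1.2in,right=1.2in,top=1in,bottom=1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Localized states at a fixed frequency vector]{Localized States at Almost Every Energy for Quasi-Periodic Operators with a Fixed Frequency Vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
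We consider one-dimensional Schr\"odinger operators with an arbitrary analytic potential on a torus of any dimension and an arbitrary Diophantine frequency vector. In the regime of positive Lyapunov exponents we prove that almost every energy, with respect to the density of states, is an eigenvalue with an almost exponentially decaying eigenfunction, and that such eigenvalues are dense in the spectrum for almost every phase. No frequencies are removed and the coupling need not be large. We also confine any continuous spectrum to a degenerate class of eigenvalue branches, and we obtain absolutely continuous spectrum for the dual operators on $\Z^d$.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

For a one-dimensional ergodic operator, a positive Lyapunov exponent suggests that quantum states are localized. It does not prove it. If two distant regions support states of almost the same energy, a particle can tunnel between them, and infinitely many such double resonances can destroy all eigenvalues.

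For analytic quasi-periodic potentials, Bourgain and Goldstein \cite{BG} avoided double resonances by deleting a null set of frequencies. Wang and Damanik \cite{WD} carried this method over to CMV matrices and quantum walks, and Zhang and Piao \cite{ZP} extended their work to several frequencies. The deleted set depends on the model and has no arithmetic description, so these theorems say nothing about any particular frequency.

For one frequency, results at a fixed Diophantine frequency include those of Eliasson \cite{El} and Cao, Shi and Zhang \cite{CSZ} at large coupling, and of Jitomirskaya \cite{J} for the cosine. Ge and Jitomirskaya \cite{GJ} recently settled the case of general analytic potentials. Their proof rests on the fact that a given energy singles out finitely many phases modulo the dynamics.

With several frequencies, a given energy singles out a hypersurface of phases, and much less is known; see \cite{GSV16,GSV}. We know of no earlier result that derives the existence of a single eigenvalue from positivity of the Lyapunov exponent, for a general analytic potential and a prescribed Diophantine vector. In this paper we prove that localized states exist at almost every energy. We work with Schr\"odinger operators, where the problem originates, and make no claim about CMV matrices.

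\subsection{Quasi-periodic operators}

Let $d\ge1$, let $v:\T^d\to\R$ be real analytic, and let $\omega\in\T^d$ be \emph{Diophantine}: $\|k\cdot\omega\|\ge c|k|^{-C}$ for all $k\in\Z^d\setminus\{0\}$. For $x\in\T^d$ define
\[
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\omega)\psi(n)
\]
on $\ell^2(\Z)$. Let $\Sigma$ be the common spectrum and $\mu_{x,\varphi}$ the spectral measure of a vector $\varphi$. We use the measure
\[
\nu(dx,dE)=dx\,\mu_{x,\delta_0}(dE).
\]
Its energy marginal is the density of states $d\CN$, and $\nu_E$ denotes its conditional measure at energy $E$.

\subsection{Transfer matrices and Lyapunov exponent}

For an interval $I\subset\Z$, let $H_I(x)$ be the Dirichlet restriction, and put $f_I(x,E)=\det(H_I(x)-E)$ and $G_I=(H_I-E)^{-1}$. The entries of the transfer matrix $M_{[a,b]}$ are, up to sign, the determinants for $[a,b]$, $[a+1,b]$, $[a,b-1]$ and $[a+1,b-1]$. By the Thouless formula, the Lyapunov exponent is
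\[
L(E)=\lim_{n\to\infty}\frac1n\int\log\|M_{[1,n]}(x,E)\|\,dx=\int\log|E-E'|\,d\CN(E').
\]

\subsection{Main Theorem}

We call an eigenvalue \emph{localized} if its eigenfunction satisfies
\begin{equation}\label{decay}
|\psi(n)|\le C_\e\exp(-|n|^{1-\e})\quad\text{for every }\e>0.
\end{equation}
Let $d\CN_{\rm loc}(A)$ be the $\nu$-measure of the pairs $(x,E)$ for which $E\in A$ is a localized eigenvalue of $H(x)$.

\begin{theorem}\label{main}
Let $v$ be real analytic on $\T^d$ and let $\omega$ be Diophantine. On $\{L>0\}$, the measures $d\CN_{\rm loc}$ and $d\CN$ are equivalent, and both are absolutely continuous. In particular:
\begin{enumerate}
\item $d\CN$-almost every $E$ with $L(E)>0$ is a localized eigenvalue of some $H(x)$;
\item for almost every $x$, the localized eigenvalues of $H(x)$ are dense in $\Sigma\cap\{L>0\}$.
\end{enumerate}
\end{theorem}

This follows from a more precise statement. In Section~\ref{s.germs} we attach to $\nu$-almost every $(x,E)$ with $L(E)>0$ a \emph{germ} $J(x,E)=(J_\alpha)_{\alpha\in\Z_+^d}$. It is the limit of the Taylor data, in the phase, of the finite-volume eigenvalue closest to $E$. Its space of \emph{flat directions} is
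\[
V(x,E)=\Big\{\xi\in\R^d:\ \sum_i\xi_iJ_{\alpha+e_i}=0\text{ for all }\alpha\Big\}.
\]
We call $(x,E)$ \emph{regular} if $J(x,E)$ has a neighborhood, in the product topology, in which $\nu_E$-almost every germ has at least $\dim V(x,E)$ independent flat directions.

\begin{theorem}\label{regular}
For $\nu$-almost every regular $(x,E)$ with $L(E)>0$, the energy $E$ is a localized eigenvalue of $H(x)$.
\end{theorem}

Every germ without flat directions is regular. So is every germ for which $\dim V$ takes its $\nu_E$-essential minimum.

\begin{remark}
These results fall short of full Anderson localization in two respects. The decay \eqref{decay} is slightly weaker than exponential. Also, we do not exclude continuous spectrum carried by irregular germs, which are flat to infinite order in some direction and are limits of less flat germs at the same energy. We know of no example in which such germs have positive measure.
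\end{remark}

The proof does not remove resonances. We first show that only boundedly many regions resonate, and that their eigenvalue branches are translates of one another (Section~\ref{s.count}). By unique continuation, the gaps between these branches then stay essentially constant as the phase moves. The tunneling amplitude between two regions, on the other hand, blows up whenever a state lying between them crosses their energy. These two facts are incompatible with an eigenfunction that lives in both regions (Section~\ref{s.elim}).

Moving the parameter until a third state crosses two parallel ones is also central to \cite{GJ}, where the contradiction comes from an ordering of roots. Our unique continuation step is in the spirit of the quasi-analytic classes of Borel and Gonchar.

\section{Large Deviation Estimates and Their Consequences}\label{s.ldt}

In this section we collect the finite-volume tools. Fix a compact interval $\CK$ with $L\ge\gamma>0$ on a neighborhood of it. The estimates of this section are uniform for energies near $\CK$. Constants $c,C$ may change from line to line, all scales are large, and we ignore rounding to integers. We write $B(x,r)$ for a polydisc, or for its real points when measures are involved.

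\subsection{Known estimates}

The following results of \cite{GS01,GS08,GSV16} are collected in \cite[Section~2]{GSV}.

\begin{prop}\label{ldt}
There is $\tau\in(0,1)$ such that for real $E$ and $|I|=n$ large:
\begin{enumerate}
\item[(a)] $\log\|M_I(x,E)\|\le nL(E)+n^{1-\tau}$ for all $x\in\T^d$;
\item[(b)] $\log|f_I(x,E)|\ge nL(E)-n^{1-\tau}$ for $x$ outside a set of measure $e^{-n^\tau}$;
\item[(c)] the inequality in {\rm(b)} holds whenever $\|G_I(x,E)\|\le e^{n^\tau}$.
\end{enumerate}
\end{prop}

By \cite{GS01}, $L$ and $\CN$ have the modulus of continuity $\varpi(r)=C\exp(-|\log r|^c)$. For $L$ this extends to complex energies by harmonicity. Subharmonicity in $E$ in each half-plane, followed by the three lines theorem in the phase, gives
\begin{equation}\label{upper}
\log\|M_I(z,E)\|\le|I|(L(E)+Cr)+C|I|^{1-\tau}\qquad(|{\rm Im}\,z|,|{\rm Im}\,E|\le r).
\end{equation}
If also $|E-E_0|\le r$, Cramer's rule yields
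\begin{equation}\label{cramer}
|G_I(z,E;j,k)|\le|f_I(z,E)|^{-1}\exp\big((|I|-|j-k|)L(E_0)+C|I|\varpi(r)+C|I|^{1-\tau}\big).
\end{equation}

We use \emph{Cartan's estimate} in the following form \cite[Lemma~2.15]{GS08}. Suppose $F$ is holomorphic with $|F|\le1$ on $B(y,4\rho)$, and $|F|\le e^{-T}$ on a real subset of $B(y,\rho)$ of relative measure $\delta$. Then $|F|\le\exp(-cT/\log^C(2/\delta))$ on the polydisc $B(y,\rho)$.

Two facts follow from the Wronskian identity. First, the eigenvalues of $H_I(x)$ are $e^{-C|I|}$-separated. Second, suppose the endpoints of $I$ and $I'$ differ by at most one, and take unit eigenvectors of $H_I$ and $H_{I'}$ with eigenvalues within $\eta$ of $E$. Let $p_-$ be the product of their values at their respective left endpoints if these endpoints differ, and $0$ otherwise. Define $p_+$ in the same way on the right. Then
\begin{equation}\label{wr}
\big||p_-|-|p_+|\big|\le2\eta.
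\end{equation}

\subsection{Good intervals and approximate eigenfunctions}

\begin{lemma}\label{slow}
Let $F$ be holomorphic with $|F|\le e^N$ on $B(y,4\rho)$, and let $0<\delta<1$. For real $x\in B(y,\rho)$ outside a set of relative measure $N^C\delta$,
\[
|F(x+z)-F(x)|\le\frac{|z|}{\delta\rho}\big(|F(x)|+e^{-N}\big)\qquad(|z|\le\delta\rho).
\]
\end{lemma}

\begin{proof}
A Taylor polynomial $P$ of degree $CN$ is within $e^{-N}/10$ of $F$ on $B(y,2\rho)$. For a polynomial $Q$ of degree $D$ in one variable, $|Q'|>K|Q|$ can hold only within $D/K$ of a root. Apply this on coordinate lines to every derivative of $P$, with $K=(4d\delta\rho)^{-1}$. Outside a set of the stated measure, $|\partial^\alpha P(x)|\le K^{|\alpha|}|P(x)|$ for all $\alpha$. Now sum the Taylor series at $x$ and use the Schwarz lemma.
\end{proof}

Call $I$ \emph{good} for real $(x,E)$ if $\log|f_I|\ge|I|L(E)-2|I|^{1-\tau}$.

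\begin{lemma}\label{few}
There is $c_1>0$ such that for every $\e>0$, large $N$, $N^\e\le\ell\le N^{c_1}$ and every $(x,E)$, all but $N^{1-c_1}$ of the intervals $n+[1,\ell]$ with $|n|\le N$ are good.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{slow} to $f_{[1,\ell]}$ with $\delta=N^{-c}$, and use Proposition~\ref{ldt}(b). In a grid of cubes of side $c\delta$, the interval $[1,\ell]$ is good throughout every cube outside a family of total measure $e^{-\ell^\tau}+\ell^C\delta$. The orbit has discrepancy $O(N^{-c'})$. Take $c_1\ll c\ll c'$.
\end{proof}

A \emph{$T$-mode} for $(x,E)$ is a finitely supported unit vector $\varphi$ with $\|(H(x)-E)\varphi\|\le e^{-T}$. Put $c_0=c_1(1-\tau/2)$. Lemma~\ref{few}, \eqref{cramer} and Poisson's formula give the following principle.

\smallskip
\noindent\emph{Cutting.} If $|{\rm Im}\,E|\le e^{-N^{c_0}}$, $|\psi|\le1$ and $|(H(x)-E)\psi|\le e^{-N}$ on an interval of length $N/4$, then $|\psi|\le e^{-5N^{c_0}}$ at two consecutive sites of that interval.
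\smallskip

Truncating $\psi$ at such sites on both sides of a large entry produces an $N^{c_0}$-mode.

\begin{lemma}\label{persist}
Let $N^\e\le\ell\le N$ and $I=n+[-\ell,\ell]$. Let $z\mapsto(X(z),E(z))$ be holomorphic on a polydisc $B(0,4\rho)$ and real for real $z$, with values within $1/\ell$ of a point of $\T^d\times\CK$. Suppose that for a set of real $z\in B(0,\rho)$ of relative measure $N^{-C}$ there is $\chi$ with
\[
|\chi|\le1,\qquad|\chi(n)|\ge N^{-C},\qquad|(H(X(z))-E(z))\chi|\le e^{-\ell^2}\ \text{ on }I.
\]
Then for every real $z\in B(0,\rho)$ there is an $\ell^\tau/5$-mode for $(X(z),E(z))$ supported in $I$.
\end{lemma}

\begin{proof}
On the given set, \eqref{cramer} and Poisson's formula force all four entries of $M_I$ to be at most $\exp(|I|L-\gamma\ell/2)$. By \eqref{upper} and Cartan's estimate, they are at most $\exp(|I|L-\ell/\log^CN)$ on $B(0,\rho)$. By Proposition~\ref{ldt}(c), each of the four Dirichlet operators has an eigenvalue within $\eta=e^{-\ell^\tau}$ of $E(z)$.

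By \eqref{wr}, for each of the two right endpoints, one eigenvector has left boundary value at most $\sqrt{2\eta}$. Applying \eqref{wr} to these two vectors shows that one of them has right boundary value at most $2\eta^{1/4}$.
\end{proof}

\begin{lemma}\label{ids}
There is $c>0$ such that, for $m=|I|$ large and every $(x,E)$, the number of eigenvalues of $H_I(x)$ below $E$ lies between $m\CN(E-m^{-c})-m^{1-c}$ and $m\CN(E+m^{-c})+m^{1-c}$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth step of width $\eta$. Then ${\rm Tr}\,\phi(H_I)=\sum_{n\in I}\langle\delta_n,\phi(H)\delta_n\rangle+O(\eta^{-C})$. The sum is a Birkhoff sum of a function with Lipschitz constant $O(\eta^{-C})$. Now use the discrepancy bound.
\end{proof}

\subsection{Eigenvalue branches}

\begin{lemma}\label{rigid}
Consider at most $10N^2$ intervals $I$ of length at most $3N$, and let $e^{-N}\le\delta\le N^{-C_0}$, where $C_0\ge10$ is a suitable constant. For $x$ outside a set of measure $\delta^{1/3}$, the eigenvalues and eigenprojections of all these $H_I$ are holomorphic on $B(x,\delta)$. Moreover, if $F$ is a difference of two such eigenvalues or an entry of such a projection, then
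\begin{equation}\label{rig}
|F(x+z)-F(x)|\le\frac{|z|}\delta\big(|F(x)|+e^{-N^2}\big)\qquad(|z|\le\delta).
\end{equation}
\end{lemma}

\begin{proof}
The discriminants are at most $e^{CN^2}$ near $\T^d$ and at least $e^{-CN^3}$ on $\T^d$. By Lemma~\ref{slow}, they do not vanish on $B(x,10\sqrt\delta)$ for $x$ outside a set of measure $N^C\sqrt\delta$. On these polydiscs the eigenvalues and projections are holomorphic and bounded by $e^{N^5}$. Apply Lemma~\ref{slow} again, on cubes of side $\sqrt\delta$.
\end{proof}

We call such $x$ \emph{$\delta$-rigid} for the family, and the eigenvalue functions \emph{branches}. For the family of all subintervals of $[-N,N]$ we say \emph{$(N,\delta)$-rigid}. We will use repeatedly that two branches which are close at one point of $B(x,\delta/2)$ are close on $B(x,\delta)$, and hence have close derivatives.

\section{Germs of Eigenvalue Branches}\label{s.germs}

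In this section we define the germs and show that their distribution is absolutely continuous, with an estimate.

Put $\kappa=c_0/10$ and $\delta_M=\exp(-M^\kappa)$. Call $(x,E)$ \emph{$N$-visible} if for every $M\ge N$ the phase $x$ is $(M,\delta_M)$-rigid and $(x,E)$ has an $M^{c_0}$-mode supported in $[-M,M]$.

\begin{lemma}\label{visible}
For $x$ outside a set of measure $\exp(-N^\kappa/4)$ and every unit vector $\varphi$ supported in $[-N/2,N/2]$, the energies in $\CK$ that are not $N$-visible have $\mu_{x,\varphi}$-measure at most $\delta_N$.
\end{lemma}

\begin{proof}
The sequence $\psi(n)=d\mu_{x,\delta_n,\varphi}/d\mu_{x,\varphi}$ solves the eigenvalue equation and satisfies $\langle\varphi,\psi\rangle=1$ and $\int|\psi(n)|^2d\mu_{x,\varphi}\le1$. Hence $|\psi(n)|\le(1+|n|)/\delta_N$ for all $n$, outside a set of energies of measure $\delta_N$. Now cut $\psi$ and use Lemma~\ref{rigid}.
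\end{proof}

For an $N$-visible point, let $\lambda^M$ be the branch of $H_{[-M,M]}$ closest to $E$ at $x$. By \eqref{rig}, $|\lambda^{M+1}-\lambda^M|\le Ce^{-M^{c_0}}$ on $B(x,\delta_{M+1})$. By the Cauchy estimates, the limits $J_\alpha(x,E)=\lim_M\partial^\alpha\lambda^M(x)$ exist and
\begin{equation}\label{jet}
|J_\alpha-\partial^\alpha\lambda^N(x)|\le\alpha!\,\exp(-N^{c_0}/2)\qquad(|\alpha|\le N^{4\kappa}).
\end{equation}
The same comparison gives $J(x+\omega,E)=J(x,E)$. Note that $J_0=E$.

For a unit vector $\xi\in V(x,E)$, Taylor's formula and \eqref{jet} give $|\partial_\xi\lambda^N|\le\exp(-N^{3\kappa})$ on $B(x,\delta_N/4)$. If $y$ is $(N,\delta)$-rigid, $\delta\ge N^{-C}$ and $|x-y|\le\delta/10$, the three circles theorem then gives
\begin{equation}\label{flat}
|\partial_\xi\lambda^N|\le\exp(-N^\kappa)\quad\text{on }B(y,\delta/2).
\end{equation}

Write $\bJ$ for the germ truncated at a fixed finite order, and $\bJ\lambda(y)$ for the corresponding derivatives of a function $\lambda$ at $y$. Let $u=(J_{\alpha_1},\dots,J_{\alpha_l})$, and split the coordinates as $x=(x',x'')$ with $x'\in\R^l$. If the order is large enough, the Jacobian $\partial u/\partial x'$ is a function of $\bJ$. Put $\rho_M=\exp(-M^{2\kappa})$. Let $\zeta_M$ be a smooth mollifier at scale $\rho_M$ that is at least $c\rho_M^{-l}$ on $B(0,\rho_M)$.

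\begin{lemma}\label{density}
Let $\mathcal C$ be a compact set of truncated germs on which $J_0\in{\rm int}\,\CK$ and $\det\partial u/\partial x'\ne0$. Let $0\le F(x,\bJ)\le1$ be Lipschitz and supported in $\T^d\times\mathcal C$. Then $u_*(F\nu)$ has a density $h_F$. If $M$ is large in terms of $\mathcal C$ and ${\rm Lip}\,F\le1/\delta_M$, then
\[
\|h_F-h_F*\zeta_M\|_{L^1}\le\exp(-M^\kappa/5).
\]
\end{lemma}

\begin{proof}
Define $\nu^M$ like $\nu$, but use $H_{[-M,M]}$ and the derivatives of its branches, and keep only the cubes of side $\delta_M^C$ that contain an $(M,\delta_M)$-rigid point. For a Lipschitz function $\Psi$ supported in $\T^d\times\mathcal C$, we claim that
\begin{equation}\label{weak}
\Big|\int\Psi\,d\nu-\int\Psi\,d\nu^M\Big|\le({\rm Lip}\,\Psi)\,e^{-M^{c_0}/4}+C\|\Psi\|_\infty e^{-M^\kappa/4}.
\end{equation}
Indeed, fix $x$ as in Lemma~\ref{visible}. By \eqref{rig}, $\lambda(x)\mapsto\Psi(x,\bJ\lambda(x))$ extends from the eigenvalues to a function $\phi$ supported in $\CK$ with ${\rm Lip}\,\phi\le\delta_M^{-C}{\rm Lip}\,\Psi$. By \eqref{jet}, $\phi(E)$ approximates $\Psi(x,\bJ(x,E))$ at visible points. Let $\eta=e^{-M^{c_0}}$. Cutting $G_{[-M,M]}(x,E+i\eta)\delta_0$ shows that the Borel transforms of the two spectral measures of $\delta_0$ differ by at most $\eta$ on $\CK+i\eta$. So their integrals of $\phi$ differ by $O(\eta|\log\eta|\,{\rm Lip}\,\phi)$. This proves \eqref{weak}.

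On each retained cube, for each branch on which $F\not\equiv0$, the map $x\mapsto(u,x'')$ is a diffeomorphism with Jacobian bounded below. Its derivatives up to order two, and the gradient of the spectral weight, are at most $\delta_M^{-C}$. Hence the density $h^M$ of $u_*(F\nu^M)$ has total variation at most $\delta_M^{-C}$, and $\|h^M-h^M*\zeta_{M'}\|_1\le\rho_{M'}\delta_M^{-C}$ for every $M'$.

By \eqref{weak} and duality, $\|(u_*(F\nu)-h^M)*\zeta_{M'}\|_1\le Ce^{-M^\kappa/4}$ for $M'=M-1$ and $M'=M$. Therefore $\|h^{M+1}-h^M\|_1\le Ce^{-M^\kappa/4}$. Summing over all larger scales proves both assertions.
\end{proof}

\begin{coro}\label{ac}
On $\{L>0\}$ we have $(J_{e_1},\dots,J_{e_d})\ne0$ for $\nu$-almost every point, and $d\CN$ is absolutely continuous there.
\end{coro}

\begin{proof}
Almost every $x$ is $(N,N^{-C_0})$-rigid for all large $N$. Suppose that $V(x,E)=\R^d$. By \eqref{flat}, for all large $N$ the energy $E$ lies in one of $N^C$ intervals of length $C\delta_N$, independent of $x$. Since $\sum_NN^C\varpi(C\delta_N)<\infty$, such points form a null set.

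If the gradient vanishes but $V\ne\R^d$, then $J_\alpha=0\ne J_{\alpha+e_i}$ for some $\alpha$ and $i$. This is a null event by Lemma~\ref{density} with $u=J_\alpha$. Finally, apply the lemma with $u=J_0$.
\end{proof}

\section{Counting Resonances}\label{s.count}

In this section we show that boundedly many regions resonate with a regular point, and that resonant branches are translates of each other.

\subsection{Typical points}

Let $(x,E)$ be regular, with $E\in{\rm int}\,\CK$. Put $V=V(x,E)$ and $k=\dim V$. Choose a coordinate vector $e$ with $J_e\ne0$. Choose $u=(J_0,J_{\alpha_2},\dots,J_{\alpha_{d-k}})$ and $d-k$ coordinates $x'$, including the direction $e$, with $\det\partial u/\partial x'\ne0$. Then $V$ is the kernel of $\partial u/\partial x$.

Choose a large truncation order and a small rational ball $O\ni\bJ(x,E)$. We require that $J_0\in{\rm int}\,\CK$, $J_e\ne0$ and $\det\partial u/\partial x'\ne0$ on $\overline O$, and that $E$ belongs to
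\[
\CE=\{E':\ \nu_{E'}(\bJ\in O,\ \dim V<k)=0\}.
\]
By Lemma~\ref{density}, the restriction of $\bJ_*\nu$ to $O$ has the form $\int\pi_u\,du$, with finite measures $\pi_u$ on the fibers of $u$. Let $u_0=u(x,E)$.

There are countably many such choices. After discarding a $\nu$-null set, we may therefore assume that $(x,E)$ is \emph{typical} in the following sense.
\begin{enumerate}
\item[(T1)] There is a nonzero polynomially bounded solution. For large $N$, the point is $N$-visible and $x$ is $(N,N^{-C_0})$-rigid.
\item[(T2)] $E$ is a Lebesgue density point of $\CE$. Also $\CN'(E)>0$ and $\int|E-E'|^{-1/2}d\CN(E')<\infty$. By the Thouless formula, $L(E')\le L(E)+C|E'-E|^{1/2}$ for complex $E'$.
\item[(T3)] $u_0$ is a Lebesgue point of $u\mapsto\pi_u(O)$. It is a density point of each set
\[
\mathcal U(O',t)=\{u:\ \pi_u(O'\setminus\{z\})<t\text{ for some }z\}
\]
that contains it, where $O'$ is a rational ball and $t$ is rational.
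\end{enumerate}
From now on unnumbered constants may depend on the typical point.

\subsection{Moving along flat directions}

Fix $\e>0$, and let $N$ be large and $N^\e\le R\le N^{1/10}$. Let $y$ be $(N,\delta)$-rigid with $N^{-C}\le\delta\le N^{-C_0}$.

A \emph{sheet} at $y$, of scale $R$ and center $n$, is a branch of $H_{n+[-R,R]}$ whose unit eigenvector at $y$ has modulus at least $R^{-2}$ at some site within $R/2$ of $n$. We always have $|n|\le N/3$. By \eqref{rig}, this entry stays above $R^{-2}/2$ on the real part of $B(y,\delta^2)$, so cutting gives $R^{c_0}$-modes along the sheet.

Conversely, expand a $T$-mode for $(y',E')$ in eigenvectors, where $y'\in B(y,\delta^2)$ and the mode is supported within $R/2$ of $n$. This gives a sheet $\lambda$ at $y$ with $|\lambda(y')-E'|\le Re^{-T}$.

Fix $C_1\ge4$ so that the truncated germ of any branch varies by $o(1)$ on $B(y,\delta^{C_1})$.

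\begin{lemma}\label{upgrade}
Let $\lambda$ be a sheet at $y$ with $\bJ\lambda(y)=\bJ(x,E)+o(1)$. Suppose that $\CE$ fills at least half of the interval of radius $\delta^{2C_1}$ about $\lambda(y)$. Then there is a $k$-dimensional space $V'$ such that $|\partial_\xi\lambda|\le\exp(-R^{c_0/5})$ on $B(y,\delta/2)$ for all unit vectors $\xi\in V'$.
\end{lemma}

\begin{proof}
Define $M$ by $M^\kappa=R^{c_0/4}$. Let $F(y',\bJ)$ be a cutoff to the region where $|y'-y|\le\delta^{C_1}$, $|J_0-\lambda(y')|\le\delta_M^{1/2}$ and $\bJ\in O$. Let $\tilde\nu=\sum_mdy'\,\mu_{y',\delta_m}$, summed over the interval of the sheet. Each summand is a translate of $\nu$, so Lemma~\ref{density} applies to it with $u=J_0$.

The measure $\tilde\nu$ dominates the spectral measures of the modes along the sheet. Up to a negligible error, these are concentrated on $N$-visible points within $\exp(-R^{c_0}/2)\ll\rho_M$ of $\lambda(y')$. Since $|\partial_e\lambda|\ge c$, the mollified energy density of $F\tilde\nu$ is at least $N^{-C}$ on all but a negligible part of the given interval. By Lemma~\ref{density}, the same holds without mollification.

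So $F\tilde\nu$ gives mass at least $N^{-C}$ to $\CE$. Hence there is an $N$-visible point with $F>0$ and $\dim V\ge k$. Its branch $\lambda^N$ is within $C\delta_M^{1/2}$ of $\lambda$ by \eqref{rig}. Now use \eqref{flat}.
\end{proof}

Call a sheet $\lambda$ at $x$ \emph{resonant} if its center lies in $[-N/4,N/4]$ and $|\lambda(x)-E|\le\exp(-N^\e)$. Lemma~\ref{upgrade} applies to it. The resulting space $V_\lambda$ is within $\exp(-N^{c\e})$ of $V$, because $\partial u/\partial x$ almost annihilates it.

Put $\bB=B(x,N^{-C_0C_1})$ and $\delta'=N^{-C}$ with $C$ large. For $y\in\bB$ and $\xi\in V_\lambda$ with $|\xi|\le C$, call $(y,\xi)$ \emph{admissible} if
\begin{itemize}
\item all points $y_j=y+j\xi/R$ with $0\le j\le\sqrt N$ are $(N,\delta')$-rigid, and
\item $\CE$ fills at least two thirds of the interval of radius $\delta'^{2C_1}$ about $\lambda(y)$.
\end{itemize}
For each $\xi$, the proportion of admissible $y\in\bB$ is $1-o(1)$, uniformly in $\xi$. This follows from Lemma~\ref{rigid} and (T2).

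\begin{lemma}\label{move}
There is $c_2\in(0,\kappa)$, independent of $\e$, with the following property. If $(y,\xi)$ is admissible, there are sheets $\lambda_j$ at $y_j$, starting from $\lambda_0=\lambda$, whose consecutive centers differ by at most $R$ and which satisfy
\[
|\lambda_j(y_j+z)-\lambda(y+z)|\le\exp(-R^{c_2})\qquad(|z|\le\delta'/20).
\]
\end{lemma}

\begin{proof}
Let $\ell=R^{c_0/20}$ and $\eta=\exp(-\ell^{\tau/2})$. We construct inductively sheets $\lambda_j$ and real points $y_j^*$ with $|y_j^*-y_j|\le j\sqrt\eta$ and
\[
|\lambda_j(y_j^*+z)-\lambda(y+z)|\le j\eta\qquad(|z|\le\delta'/10).
\]
This suffices for the lemma.

Given $\lambda_j$, Lemma~\ref{upgrade} supplies a space $V_j$. Comparing the matrices $\partial u/\partial x$ of $\lambda_j$ at $y_j^*$ and of $\lambda$ at $y$, we find $\xi_j\in V_j$ with $|\xi_j-\xi|\le\sqrt\eta$. Put $y_{j+1}^*=y_j^*+\xi_j/R$.

For real $|z|\le\delta'^3$, apply Lemma~\ref{persist} to the line $t\mapsto y_j^*+z+t\xi_j$, $|t|\le2/R$, at the constant energy $\lambda_j(y_j^*+z)$. Its hypothesis holds for $|t|\le\delta'^3$, because $\lambda_j$ is flat along $\xi_j$. We obtain an $\ell^\tau/5$-mode at $y_{j+1}^*+z$, and hence a sheet at $y_{j+1}$ with almost this energy. One sheet $\lambda_{j+1}$ serves a proportion $R^{-C}$ of these $z$. Cartan's estimate then gives $|\lambda_{j+1}(y_{j+1}^*+z)-\lambda_j(y_j^*+z)|\le\eta$ for $|z|\le\delta'/10$.
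\end{proof}

The essential point in this proof is that Lemma~\ref{upgrade} restores the precision that each step loses. This is the only use of regularity.

\begin{lemma}\label{lattice}
There is $r_0>0$ such that for every $\e'>0$ and large $N$, no vector $\theta\in n\omega+\Z^d$ with $0<|n|\le N$ and $|\theta|\le3r_0$ lies within $\exp(-N^{\e'})$ of $V$.
\end{lemma}

\begin{proof}
It suffices to show that for large $n>0$, no $\theta\in n\omega+\Z^d$ with $|\theta|\le1$ is within $\exp(-n^{\e'})$ of $V$. Then only finitely many such vectors lie in $V$, and we choose $r_0<1/10$ to exclude them.

Suppose such a $\theta$ exists. Take $R=n^{1/10}$ and $N=n^C$ with $C$ large. Cutting the solution in (T1) gives a sheet $\lambda$ that is resonant for a suitably small $\e$. Apply Lemma~\ref{move} with $\xi$ the projection of $\theta$ to $V_\lambda$.

For $j\le j_*=\sqrt N/R$, the operator $H(y+j\theta)$ then has an $n^c$-mode at energy $\lambda(y)$, with $c>0$ depending on $\e'$. Consecutive centers differ by at most $R^2$. Since $H(y+j\theta)$ is a shift of $H(y)$ by $jn$, the operator $H(y)$ has $j_*$ such modes at mutual distances at least $n/2$, all within $[-2j_*n,2j_*n]$. By Poisson's formula, an interval of length $n^{c/2}$ centered at the largest entry of such a mode is not good. For large $C$ this contradicts Lemma~\ref{few}.
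\end{proof}

\subsection{The mass of a sheet}

From here on in this section, define $M$ by $M^{2\kappa}=R^{c_2/2}$.

\begin{lemma}\label{mass}
There is $c_*>0$, independent of $\e$, with the following property. Let $\lambda^{(1)},\dots,\lambda^{(p)}$ be resonant sheets whose centers are $R^3$-separated, with $p$ fixed. Let $0\le F(\bJ)\le1$ be supported in $O$ with ${\rm Lip}\,F\le1/\delta_M$. Suppose $F=1$ within distance $\delta_M$ of each set $\bJ\lambda^{(i)}(\bB)$. Then $\pi_u(F)\ge c_*p$ for a proportion $1-o(1)$ of all $u\in B(u_0,cN^{-C_0C_1})$.
\end{lemma}

\begin{proof}
For a proportion $1-o(1)$ of these $u$, each sheet has a point $y^{(i)}\in\bB$ with coordinate $u$ for which at least half of the $\xi\in V_{\lambda^{(i)}}$ with $|\xi|\le r_0$ are admissible. This follows from Fubini's theorem. Let
\[
Q_i=\{y^{(i)}+\xi+w:\ \xi\text{ admissible},\ |\xi|\le r_0,\ w\perp V_{\lambda^{(i)}},\ |w|\le c\rho_M\}.
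\]
Then $|Q_i|\ge cr_0^k\rho_M^{d-k}$.

For $z\in Q_i$, Lemma~\ref{move} with $j=R$ gives an $R^{c_0}$-mode $\varphi_{i,z}$, supported within $2R^2$ of the center of $\lambda^{(i)}$. We choose it measurably. By Lemma~\ref{visible}, \eqref{rig} and \eqref{jet}, for most $z\in Q_i$ at least half of its spectral measure lies in the shift-invariant set $\mathcal A$ where $F=1$ and the $u$-coordinate is within $\rho_M$ of $u$.

Fix a phase $\tilde x$. For each pair $(i,n)$ with $\tilde x+n\omega\in Q_i$, shift $\varphi_{i,\tilde x+n\omega}$ by $n$. We claim that these vectors have disjoint supports. If two overlapped, then $0<|n-n'|\le N$ and $(n-n')\omega\in Q_i-Q_{i'}$ modulo $\Z^d$. But $Q_i-Q_{i'}$ lies in $B(0,3r_0)$ and within $\exp(-N^{c\e})$ of $V$, contrary to Lemma~\ref{lattice}.

So the sum of the expectations of $1_{\mathcal A}(H(\tilde x))$ in these vectors, over a long interval, is at most its trace on that interval. Integrating in $\tilde x$ and dividing by the length gives $\nu(\mathcal A)\ge\frac14\sum_i|Q_i|$. Thus $h_F*\zeta_M(u)\ge2c_*p$. Since $h_F(u)=\pi_u(F)$, Lemma~\ref{density} finishes the proof.
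\end{proof}

\begin{prop}\label{bounded}
There is $p_0$ such that for every $\e>0$ and large $N$, the map $H(x)-E:\ell^2[-N/4,N/4]\to\ell^2(\Z)$ has at most $p_0$ singular values that are at most $\exp(-N^\e)$.
\end{prop}

\begin{proof}
Suppose all unit vectors of a $p$-dimensional space are $T$-modes, with $T\ge N^\e$. Choose sites $n_1,\dots,n_p$ maximizing the determinant of evaluation on this space. We get a basis with
\begin{equation}\label{pivot}
\varphi_i(n_j)=\delta_{ij},\qquad|\varphi_i|\le1,\qquad|n_i-n_j|\ge cT\quad(i\ne j).
\end{equation}
To see the last property, note that the Wronskian of $\varphi_i$ and $\varphi_j$ is at most $N^Ce^{-T}$. So $\varphi_j$ is this small at $n_i$ and $n_i+1$, and it needs distance $cT$ to grow to $1$.

Now take $T=N^\e$ and cut each $\varphi_i$ near $n_i$ at scale $R=N^{\e/4}$. This gives $p$ sheets as in Lemma~\ref{mass}, for a smaller value of $\e$. With a fixed cutoff $F$, (T3) yields $c_*p\le\pi_{u_0}(O)$.
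\end{proof}

\begin{prop}\label{translates}
There is $c_3>0$, independent of $\e$, with the following property. Let $\lambda_1,\dots,\lambda_p$ be resonant sheets of scale $N^{1/10}$. Then there are $\theta_i\in\R^d$ such that $\theta_{ij}=\theta_j-\theta_i$ satisfies
\begin{gather*}
|\lambda_j(x+te+\theta_{ij})-\lambda_i(x+te)|\le\exp(-N^{c_3})\qquad(|t|\le N^{-C}),\\
|\theta_{ij}|\le N^C\big(|\lambda_i(x)-\lambda_j(x)|+\exp(-N^{c_3})\big).
\end{gather*}
\end{prop}

\begin{proof}
On the slice through $x$ where $x''$ is constant, let $X_i(u)$ be the point at which $\lambda_i$ has coordinate $u$. Put $Z_i(u)=\bJ\lambda_i(X_i(u))$. By flatness, $\bJ\lambda_i(\bB)$ lies within $o(\delta_M)$ of the graph of $Z_i$. Lemma~\ref{mass} with $p=1$ shows that, for most $u$, the measure $\pi_u$ gives mass at least $c_*$ to the ball of radius $\delta_M^{1/2}$ about $Z_i(u)$.

Since $\pi_{u_0}$ is finite, $u_0\in\mathcal U(O',t)$ for some rational $t<c_*$ and some small rational ball $O'\ni\bJ(x,E)$. By (T3), most $u$ near $u_0$ lie in this set. For such $u$, the ball $O'$ cannot contain two disjoint sets of $\pi_u$-mass $c_*$. Hence $|Z_i(u)-Z_j(u)|\le2\delta_M^{1/2}$ for most $u$. By Cartan's estimate, $|Z_i-Z_j|\le\exp(-N^c)$ on a polydisc of radius $N^{-C}$ about $u_0$.

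The derivative of $X_i$ is the inverse of $\partial u/\partial x'$, which is a smooth function of $Z_i$. So $X_j-X_i$ is constant up to $\exp(-N^{c_3})$. The energy is a component of $u$, so $\theta_i=X_i(u_0)-x$ satisfies the first inequality. The second follows from \eqref{rig}.
\end{proof}

\section{Elimination of Tunneling at Double Resonances}\label{s.elim}

In this section we show that an eigenfunction cannot be shared by distant resonant regions.

\subsection{Wells}

Let $(x,E)$ be typical. For a scale $R$ put
\[
R_1=R^{2/\tau},\qquad R_2=R_1^2,\qquad R_3=R_2^{1/c_0},\qquad A=10/(\tau c_0).
\]
Let $\e_0>0$ be small; it will be chosen last. By Proposition~\ref{bounded}, there is $R=N^{\e_0A^i}$ with $0\le i\le p_0$ such that no singular value lies in $(e^{-R^A},e^{-R}]$. Apply \eqref{pivot} to the singular vectors below this gap. We call the resulting sites \emph{wells} and denote their set by $W$.

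Every $\varphi$ supported in $[-N/4,N/4]\setminus W$ satisfies
\begin{equation}\label{punct}
\|1_{\Z\setminus W}(H(x)-E)\varphi\|\ge e^{-2R}\|\varphi\|.
\end{equation}
Indeed, by \eqref{pivot}, such a unit vector is at distance at least $N^{-C}$ from the span of the $\varphi_i$. So $\|(H-E)\varphi\|\ge N^{-C}e^{-R}$. Pairing with $\varphi_i$ bounds $(H-E)\varphi(n_i)$ by $N$ times the left side of \eqref{punct}, plus $Ne^{-R^A}$.

Hence $\|G_I\|\le e^{2R}$ for each \emph{gap} $I$, that is, each interval strictly between consecutive wells. Next let $n$ be a well, and suppose $(n,n']$ and $(n,n'+1]$ lie in $[-N/4,N/4]\setminus W$. By \eqref{wr} and \eqref{punct}, one of these two intervals has $\|G\|\le e^{5R}$. The same holds to the left of $n$. If such intervals have length at least $R_1$, Proposition~\ref{ldt}(c) applies to them, also after a real perturbation of $(x,E)$ of size $e^{-6R}$.

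Let $b=\min(c_3,1/25)/3$. Consider a gap in $[-N^b,N^b]$ of length $m\ge N^{b/2}$. Choose $s=m\log^{11i}N$, $0\le i\le p_0$, so that no gap has length in $(s,s\log^{11}N]$. Put $T=s\log^{10}N$.

The \emph{cluster} of our gap is the maximal string of wells $n_1<\dots<n_p$ around it whose gaps $I_l=(n_l,n_{l+1})$ have length at most $s$. Let $I_j$ be the given gap. Attach flanks $I_0$ and $I_p$ of length $T$ or $T+1$ with $\|G\|\le e^{5R}$, and let $\Lambda$ be the union of these wells and intervals. In the same way, let $\Lambda_k$ consist of $n_k$ and two halves of length $R_2$ or $R_2+1$.

The \emph{test intervals} are the $I_l$, the halves of the $\Lambda_k$, and the following pairs. For each well $n_k$ and each dyadic $\ell\ge R_1$ shorter than the adjacent $I_l$, take the pair of intervals of lengths $\ell$ and $\ell+1$ in $I_l$ that are adjacent to $n_k$. There are $O(\log N)$ test intervals.

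For complex $(z,E')$, let $U_k$ be the vector on $\Lambda$ with $U_k(n_l)=\delta_{kl}$ that solves $(H_\Lambda(z)-E')U_k=0$ off the wells. The Schur complement $S=U^t(H_\Lambda-E')U$ is a symmetric tridiagonal $p\times p$ matrix, with
\begin{equation}\label{schur}
S_{l,l+1}=\pm1/f_{I_l},\qquad f_\Lambda=\det S\prod_lf_{I_l}.
\end{equation}

Fix small constants $\beta_0\ll\beta_1\ll\gamma$. Call a point $(z,E')$ within $o(1)$ of $\T^d\times\{E\}$ \emph{tame} if $\log|f_I|\ge(L(E)-3\beta_0)|I|$ for all test intervals, where one interval of each pair suffices. At a tame point,
\begin{equation}\label{Udecay}
|U_k(n)|\le\exp(CR_1-\gamma|n-n_k|/10).
\end{equation}
Indeed, for $n\in I_l$ with $|n-n_k|\ge|I_l|/10$, the bound $e^{-\gamma|n-n_k|/10}$ follows from \eqref{cramer}. Poisson's formula on the test interval of length $\ell$ then gives it for $\ell/4\le|n-n_k|\le\ell/2+2$, by downward induction on $\ell$. The last $O(R_1)$ sites are handled by the difference equation.

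The point $(x,E)$ is tame. Comparing $U_k$ with $\varphi_k$ shows that $U_k$ is a multiple of a $cR^A$-mode. Together with interlacing, this gives two facts.
\begin{itemize}
\item $H_\Lambda(x)$ has exactly $p$ eigenvalues within $e^{-5R}$ of $E$, and they are within $e^{-cR^A}$ of $E$. We call them \emph{central}.
\item $H_{\Lambda_k}(x)$ has exactly one eigenvalue within $e^{-5R}$ of $E$, and it is within $e^{-cR_2}$ of $E$.
\end{itemize}
By \eqref{Udecay}, the central eigenvectors are $cT$-modes concentrated on an interval of length $Cs$. The Wronskian argument shows that the central eigenvalues are $e^{-Cs}$-separated.

Each central branch $\lambda_i$ is within $e^{-cT}$ of a resonant sheet of scale $N^{1/10}$. Proposition~\ref{translates} therefore gives real vectors $\theta_{ik}=\theta_k-\theta_i$ with
\begin{equation}\label{rel}
\begin{gathered}
|\lambda_k(x+te+\theta_{ik})-\lambda_i(x+te)|\le e^{-cT}\qquad(|t|\le N^{-C}),\\
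e^{-Cs}\le|\theta_{ik}|\le N^C|\lambda_i(x)-\lambda_k(x)|\qquad(i\ne k).
\end{gathered}
\end{equation}

Given $\e>0$, we say that the cluster \emph{tunnels} if some central unit eigenvector $\chi$ satisfies
\begin{equation}\label{tunnel}
|\chi(n_{k_-})\chi(n_{k_+})|\ge\exp(-m^{1-\e})\quad\text{for some }k_-\le j<k_+.
\end{equation}

\begin{prop}\label{notunnel}
Fix $\e>0$. For $\nu$-almost every typical point, if $\e_0$ is small enough, then no cluster tunnels for any large $N\in\{2^i\}$.
\end{prop}

The rest of this section is the proof. By splitting the typical points into countably many sets, we may assume that $e$, $p_0$, all constants and all thresholds for $N$ are uniform. In a bound of the form $R^C$, the exponent never depends on $\e_0$.

\subsection{Reduction to a segment}

Fix one of the possible values of $R$. We show that the phases with a tunneling cluster have measure $O(1/R)$. The Borel--Cantelli lemma then applies.

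Let $\lambda$ be the branch of $H_{[-R_3,R_3]}$ closest to $E$, so that $|\lambda(x)-E|\le e^{-R_2}$. Divide $\T^d$ into cubes $Q$ of side $R_3^{-3C_0}$, and fix $Q$ and $\lambda$.

We claim that only $R^C$ sites can occur as cluster wells for points with this $Q$ and $\lambda$. Near such a well of a phase $\tilde x$, cutting $\varphi_k$ gives a sheet of scale $R_3$. It is within $e^{-R_2/2}$ of $\lambda$ on $B(\tilde x,N^{-C})$. Apply Lemma~\ref{persist} to $z\mapsto(z,\lambda(z))$ with $\ell=R_2^{1/3}$. It gives a $3R$-mode within $2R_3$ of the well for every phase in $Q$. By \eqref{punct}, the well is within $2R_3$ of the set $W$ of any one fixed point with this $Q$ and $\lambda$. This proves the claim.

So for each $Q$ there are at most $R^C$ choices of $\lambda$, the cluster, $\Lambda$, the $\Lambda_k$, $j$ and $k_\pm$. Fix one choice. Discard the phases that are not $\delta$-rigid for the family $\{\Lambda_1,\dots,\Lambda_p,[-R_3,R_3]\}$, where $\delta=R^{-C}$ with $C$ so large that all discarded phases together have measure at most $1/R$.

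Let $X\subset Q$ be the set of remaining tunneling phases. It suffices to show that $|X|\le R^{-C_2}|Q|$ for any given $C_2$. Suppose this fails, and put $r_1=\delta R_3^{-3}$. Then $X$ occupies a proportion at least $R^{-C_2}/2$ of some segment of length $r_1/10$ parallel to $e$.

Let $x\in X$ lie on this segment, with energy $E$ and vectors $\theta_{ik}$ from \eqref{rel}. Put $x(t)=x+te$, $L_0=L(E)$ and $w=e^{-\beta_1R_2}$. We work in the complex \emph{tube}
\[
|t|<r_1,\qquad|E'-\lambda(x(t))|\le w.
\]
A \emph{zero} will mean a point of the tube with $f_\Lambda(x(t),E')=0$.

\subsection{Unique continuation}

We first show that there is no tame zero with $|E'-\lambda|=w$. Write $f_{\Lambda_k}$ as a product over its branches. By \eqref{rig}, the resonant factor has modulus at least $w/2$. Every other factor is within a factor $1+O(R_2^{-2})$ of its value at $t=0$ and the resonant eigenvalue. The product of these values is $|\partial_Ef_{\Lambda_k}|$ there, which is at least $|f_{\Lambda_k\setminus\{n_k\}}|$ there. Hence, by Proposition~\ref{ldt}(c) and \eqref{upper},
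\[
|f_{\Lambda_k}/f_{\Lambda_k\setminus\{n_k\}}|\ge w\,e^{-o(R_2)}.
\]
At a tame point this quotient equals $S_{kk}+O(e^{-\gamma R_2/20})$, by \eqref{Udecay}. The off-diagonal entries of $S$ are $O(e^{-cR^A})$. So $\det S\ne0$, as claimed.

Define plurisubharmonic functions on the tube by
\begin{align*}
B(t,E')&=\sum_{i,k}\sum_I\Big(\frac1{|I|}\log|f_I(x(t)+\theta_{ik},E')|-L_0\Big),\\
q_i(t,E')&=\frac1T\max_k\big(\log|f_\Lambda(x(t)+\theta_{ik},E')|-|\Lambda|L_0\big).
\end{align*}
Here $I$ runs over the test intervals, and from each pair we take the larger term. By \eqref{upper}, each $q_i$ and each summand of $B$ is at most $\log^{-100}N$. In particular, $B\ge-2\beta_0$ implies that all points $(x(t)+\theta_{ik},E')$ are tame.

Let $\Theta\le B+o(1)$ be plurisubharmonic and continuous with values in $[-\infty,\infty)$. Put
\[
\Theta^*(t)=\max\big(-\beta_0,\ \max\{\Theta(t,E'):(t,E')\text{ is a zero}\}\big).
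\]
Zeros near the boundary $|E'-\lambda|=w$ do not contribute, so $\Theta^*$ is continuous. Away from the isolated zeros of the discriminant of $f_\Lambda$, it is locally a maximum of subharmonic functions. Hence $\Theta^*$ is subharmonic.

Take $\Theta=B+\sum_iq_i$. For real $|t|\le N^{-C}$, the zeros are the central branches, and \eqref{rel} gives $q_i\le-c$ on the $i$th one. So $\Theta^*\le-c$ on this short segment. Its harmonic measure in $|t|<r_1$, seen from $|t|\le r_1/2$, is at least $c/\log N$. Therefore
\begin{equation}\label{cont}
B+\sum_iq_i\le-c/\log N\quad\text{at every zero with }|t|\le r_1/2.
\end{equation}

\subsection{The structure at real points}

Let $(y,E')$ be real and tame, with $|y-x|\le2r_1$ and $|E'-\lambda(y)|\le2w$. By \eqref{Udecay} and the resolvent bounds on the halves of $\Lambda_k$, the vector $U_k$ is within $e^{-cR_2}$ of the resonant eigenvector of $H_{\Lambda_k}(y)$, normalized to be $1$ at $n_k$. By \eqref{rig}, the gradient of that eigenvalue is within $e^{-cR_2}$ of $g=\nabla\lambda(y)$.

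For two such points we have the exact identity
\[
S(y,E')-S(\tilde y,\tilde E)=U(\tilde y,\tilde E)^t\big[H_\Lambda(y)-H_\Lambda(\tilde y)-(E'-\tilde E)\big]U(y,E').
\]
Consider points within $Cw$ of one reference point, and let $D={\rm diag}\,\|U_k\|^2$ at that point. Then $1\le D\le e^{CR_1}$. Let $\varrho_1\le\dots\le\varrho_p$ be the eigenvalues of $\widetilde S=D^{-1/2}SD^{-1/2}$. The identity and the Hellmann--Feynman formula give
\begin{equation}\label{affine}
\varrho_l(y,E')-\varrho_l(\tilde y,\tilde E)=g\cdot(y-\tilde y)-(E'-\tilde E)+O\big(e^{-cR_2}(|y-\tilde y|+|E'-\tilde E|)\big).
\end{equation}

Put $r=m^{-a}$, where $a>0$ is small compared with $\e$, $\tau$ and the constant in Lemma~\ref{ids}. For small $\e_0$, every fixed power of $R$ is negligible compared with $1/r$.

By \eqref{rel}, $|\nabla\lambda(x)\cdot\theta_{ik}|\ge N^{-C}|\theta_{ik}|$. Cartan's estimate and Lemma~\ref{slow} show that for all $t_0$ in our segment, outside a proportion $o(R^{-C_2})$,
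\begin{equation}\label{trans}
|\nabla\lambda(x(t))\cdot\theta_{ik}|\ge e^{-R}|\theta_{ik}|\qquad(|t-t_0|\le r).
\end{equation}

\begin{lemma}\label{real}
Consider real zeros in a range of $t$ where \eqref{trans} holds. Say that such a zero has \emph{type $i$} if $B\ge-2\log^{-2}N$ and $q_i\le-\log^{-3/2}N$. At a zero of type $i$, the nonzero eigenvalues of $\widetilde S$ are $-(1+o(1))\,g\cdot\theta_{ik}$ with $k\ne i$. Two zeros of type $i$ with $|t-\tilde t|\le w$ satisfy $|E'-\tilde E|\le C|t-\tilde t|$.
\end{lemma}

\begin{proof}
By \eqref{schur}, for each $k$ some eigenvalue $\varrho_{l(k)}(x(t)+\theta_{ik},E')$ has modulus at most $\exp(-s\log N)$. By \eqref{rel}, \eqref{affine} and \eqref{trans}, the indices $l(k)$ are distinct. Now \eqref{affine} gives the first assertion.

It follows that the number of negative eigenvalues of $S$ is the same at all zeros of type $i$. So the same $\varrho_l$ vanishes at both zeros, and \eqref{affine} gives the second assertion.
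\end{proof}

Put $B_i=B+\sum_{i'\ne i}q_{i'}$. By \eqref{cont}, a real zero with $B_i\ge-\log^{-2}N$ has type $i$. Let $h_*$ be the product of the determinants of the part of $\Lambda$ strictly to the left of $n_{k_-}$ and the part strictly to the right of $n_{k_+}$. Consider the bounded subharmonic functions
\[
\Phi_{i,h}=\Big(B_i+\frac{\log|h|}{T\log^3N}\Big)^*,\qquad h\in\{1,h_*,f_{I_0},\dots,f_{I_p}\}.
\]
Let $\mathfrak m$ be the sum of their Riesz measures on $|t|\le r_1/2$. Its mass is bounded. Put $K=R^{C_2+1}/r_1$. By the maximal inequality, we can choose $t_0$ with $x(t_0)\in X$ such that \eqref{trans} holds and
\[
\mathfrak m(B(t_0,\rho))\le K\rho\quad\text{for all }\rho>0.
\]
The Riesz representation then gives, for $|t-t_0|\le r$,
\begin{equation}\label{riesz}
|\Phi_{i,h}(t)-\Phi_{i,h}(t_0)|\le\int_0^r\frac{\mathfrak m(B(t,\rho))}\rho\,d\rho+CKr\log N.
\end{equation}

Let $E_0$ be the energy of the typical point over $x(t_0)$. At its tunneling central eigenvalue we have $B\ge-\log^{-50}N$, by Proposition~\ref{ldt}(c). By \eqref{cont}, this zero has some type $i$, which we now fix.

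We check that $B_i\ge-C\log^{-10}N$ at this zero. Let $i'\ne i$ and suppose, say, that $g\cdot(\theta_i-\theta_{i'})>0$. Choose $k$ maximizing $g\cdot\theta_k$. For every $k'$,
\[
\theta_{i'k}-\theta_{ik'}=(\theta_k-\theta_{k'})+(\theta_i-\theta_{i'}),
\]
and both terms have nonnegative inner product with $g$. So \eqref{affine} and \eqref{trans} show that all eigenvalues of $\widetilde S$ at $x(t_0)+\theta_{i'k}$ are at least $e^{-Cs}$. Thus $q_{i'}\ge-Cs/T$, as required.

Consequently $\Phi_{i,h}(t_0)\ge-C\log^{-3}N$ for every $h$. For $h_*$ this uses \eqref{tunnel} and the following identity. At a zero of type $i$, let $\chi$ be the unit null vector of $\widetilde S$. The cofactor formula, \eqref{schur} and Lemma~\ref{real} give
\begin{equation}\label{amp}
\log|\chi_{k_-}\chi_{k_+}|=\log|h_*|-\sum_l\log|f_{I_l}|-\sum_{k\ne i}\log|\theta_{ik}|+O(R_1).
\end{equation}

\subsection{A crossing inside the gap}

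There are boundedly many numbers of the form
\begin{equation}\label{Gamma}
\Gamma=-L(E_0)\sum_{l=l_1}^{l_2}|I_l|-\sum_{k\in\mathcal S}\log|\theta_{ik}|,\qquad1\le l_1\le j\le l_2<p,\quad i\notin\mathcal S.
\end{equation}
If $\e_0$ is small, we can therefore choose $\sigma\in[mr^{1/3},m/K^2]$ such that
\begin{equation}\label{nogamma}
\text{none of the numbers $\Gamma$ lies in }[-K^3\sigma,-\sigma/2].
\end{equation}

Put $\eta=\sigma K(\log^3N)/m$ and $\phi(\rho)=|\log\rho|^{-1}(\log|\log\rho|)^{-2}$. Apply the Vitali covering lemma to the discs $B(t,\rho)$ with $t$ real, $|t-t_0|\le r$, $\rho\le r$ and $\mathfrak m(B(t,\rho))>\eta\phi(\rho)$. Since $\phi$ is subadditive near $0$, their centers are covered by an open subset of $\R$ whose components $\Delta$ satisfy
\begin{equation}\label{holes}
\sum_\Delta\phi(|\Delta|)\le CKr/\eta\le r^{1/2}.
\end{equation}
In particular, $|\Delta|\le\exp(-r^{-1/3})\le w$.

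Let $\CG$ be the remaining compact subset of $[t_0-r,t_0+r]$. By \eqref{riesz}, $|\Phi_{i,h}(t)-\Phi_{i,h}(t_0)|\le C\eta$ on $\CG$. So for $t\in\CG$, all the maxima defining $\Phi_{i,h}(t)$ are attained at zeros of type $i$. By Lemma~\ref{real} there is only one such zero, $(t,E(t))$. Subtracting $\Phi_{i,1}$, we find that
\begin{equation}\label{stable}
\text{each $\log|h|$ at $(t,E(t))$ is within $K^2\sigma$ of its value at $t_0$.}
\end{equation}

Put $Y_l(t)=|I_l|L(E_0)-\log|f_{I_l}(x(t),E(t))|$ for $1\le l<p$. By \eqref{upper}, (T2) and \eqref{stable},
\begin{equation}\label{Y}
-o(\sigma)\le Y_l(t)\le2K^2\sigma\qquad(t\in\CG),
\end{equation}
because $sr^{1/2}+s^{1-\tau}=o(\sigma)$.

\begin{lemma}\label{cross}
There is $t_*\in\CG$ with $Y_j(t_*)\ge\sigma$.
\end{lemma}

\begin{proof}
We have $|\partial_e\lambda|\ge c$ and $\CN'(E_0)>0$. By Lemma~\ref{ids}, at least $cmr$ of the ordered eigenvalues of $H_{I_j}(x(t))$ lie on different sides of $E(t)$ at the two extreme points of $\CG$. On $\CG$, the function $E(t)$ is continuous and $f_{I_j}\ne0$. So each of these eigenvalues changes sides across some component $\Delta$. By Lemma~\ref{real}, it is within $C|\Delta|$ of $E(t)$ at the endpoints of $\Delta$.

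Suppose $k_\Delta$ eigenvalues change sides across $\Delta$. At an endpoint, compare $f_{I_j}$ at the energy $E(t)$ with its value at $E(t)+\sqrt{-|\Delta|}$, and use \eqref{upper}. This gives
\[
Y_j(t)\ge\tfrac13k_\Delta\big|\log|\Delta|\big|-o(\sigma).
\]
If $Y_j<\sigma$ throughout $\CG$, it follows that $k_\Delta\le C\sigma(\log^2N)\,\phi(|\Delta|)$. Summing and using \eqref{holes}, we get $cmr\le Cmr/\log N$. This is impossible.
\end{proof}

We can now finish the proof of Proposition~\ref{notunnel}. At $t_*$, the off-diagonal entries of $\widetilde S$ have moduli $\exp(-|I_l|L(E_0)+Y_l+O(R_1))$. Its nonzero eigenvalues have moduli $|\theta_{ik}|e^{O(R)}$. By \eqref{tunnel}, \eqref{amp} and \eqref{stable}, its null vector satisfies $|\chi_{k_-}\chi_{k_+}|\ge\exp(-CK^2\sigma)$.

Lemma~\ref{jacobi} in the Appendix therefore gives a number $\Gamma$ of the form \eqref{Gamma} with
\[
-CK^2\sigma\le\Gamma+\sum_{l=l_1}^{l_2}Y_l(t_*)\le CR_1.
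\]
By \eqref{Y} and Lemma~\ref{cross}, $-K^3\sigma\le\Gamma\le-\sigma/2$. This contradicts \eqref{nogamma}.\qed

\section{Proof of Theorems~\ref{main} and~\ref{regular}}

\begin{proof}[Proof of Theorem~\ref{regular}]
The interiors of countably many intervals $\CK$ cover $\{L>0\}$. Let $(x,E)$ be a typical point satisfying Proposition~\ref{notunnel} for all rational $\e>0$. Let $\psi\ne0$ be a polynomially bounded solution. Fix a small $\e$ and a large dyadic $N$.

Cutting $\psi$ near the origin and using \eqref{punct} shows that $W$ meets $[-R_3,R_3]$. Choose endpoints in $\pm[N/8,N/4]$, at distance at least $cN$ from $W$, such that the two outer flanks satisfy $\|G\|\le e^{5R}$. The proof of \eqref{Udecay} and Poisson's formula give
\begin{equation}\label{expand}
|\psi(n)|\le\sum_{n'\in W}|\psi(n')|\,e^{CR_1-\gamma|n-n'|/10}+e^{-cN}\qquad(|n|\le\sqrt N).
\end{equation}
Taking $n=0,1$, we find a well $n'$ with $|n'|\le R_2$ and $|\psi(n')|\ge e^{-CR_1}$.

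Let $n''$ be a well with $N^{2b/3}\le|n''|\le N^b$. The longest gap between $n'$ and $n''$ has length $m\ge|n''|/(2p_0)$, and its cluster contains both wells. For this cluster, the vector $\tilde\psi=\sum_k\psi(n_k)U_k$ satisfies $\|(H_\Lambda-E)\tilde\psi\|\le e^{-cT}$. The central eigenvalues are $e^{-Cs}$-separated, so $\tilde\psi$ is within $e^{-cT}$ of a multiple of one central eigenvector. The cluster does not tunnel, and hence
\[
|\psi(n')\psi(n'')|\le e^{CR_1}\exp(-m^{1-\e}).
\]
Thus $|\psi(n'')|\le\exp(-c|n''|^{1-\e})$.

Now \eqref{expand} gives $|\psi(n)|\le\exp(-|n|^{1-2\e})$ for $N^{3b/4}\le|n|\le2N^{3b/4}$. These ranges cover all large $|n|$, and $\e$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Absolute continuity is Corollary~\ref{ac}. For $d\CN$-almost every $E$ with $L(E)>0$, the points where $\dim V$ takes its $\nu_E$-essential minimum have positive $\nu_E$-measure and are regular. By Theorem~\ref{regular}, $d\CN_{\rm loc}/d\CN>0$ almost everywhere on $\{L>0\}$. This gives the equivalence of the two measures and assertion (1).

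Every rational open interval in $\{L>0\}$ that meets $\Sigma$ has positive $d\CN$-measure. So the phases with a localized eigenvalue in it form an invariant set of positive measure. By ergodicity this set has full measure, which proves (2).
\end{proof}

\section{Dual Operators on $\Z^d$}

In this section we apply Theorem~\ref{main} to the higher-dimensional operators
\[
(\widehat H(\vartheta)\phi)(k)=\sum_{l\in\Z^d}\hat v(k-l)\phi(l)+2\cos2\pi(\vartheta+k\cdot\omega)\,\phi(k).
\]

\begin{coro}
For almost every $\vartheta\in\T$, the operator $\widehat H(\vartheta)$ has a reducing subspace on which its spectral type is that of $1_{\{L>0\}}d\CN$. In particular, its absolutely continuous spectrum contains $\Sigma\cap\{L>0\}$.
\end{coro}

\begin{proof}
Aubry duality \cite{GJLS} identifies $\int^\oplus H(x)\,dx$ with $\int^\oplus\widehat H(\vartheta)\,d\vartheta$. It takes the commuting shift $\Psi(x,n)\mapsto\Psi(x+\omega,n-1)$ to multiplication by $e^{\pm2\pi i\vartheta}$.

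Let $\mathcal A$ be the set of localized eigenpairs $(x,E)$ with $L(E)>0$ whose eigenfunction has its leftmost largest entry at $0$. Give it Lebesgue measure in $x$ times counting measure. By covariance, the distribution of $E$ on $\mathcal A$ is $1_{\{L>0\}}d\CN_{\rm loc}$.

The shifts of these eigenfunctions identify a reducing subspace with $L^2(\mathcal A)\otimes\ell^2(\Z)$. On it, the two commuting operators act as multiplication by $E$ and as the bilateral shift. So for almost every $\vartheta$, the fiber is multiplication by $E$ on $L^2(\mathcal A)$. Now apply Theorem~\ref{main}.
\end{proof}

\section{Appendix}

The proof of the following lemma uses the symmetric pivoting of Bunch and Parlett \cite{BP}. All constants depend only on $p$.

\begin{lemma}\label{jacobi}
Let $Z$ be a real symmetric tridiagonal $p\times p$ matrix with nonzero off-diagonal entries $a_1,\dots,a_{p-1}$ and a unit null vector $\chi$. Let $1\le j<p$. There are $l_1\le j\le l_2$ and a set $\mathcal S$ of nonzero eigenvalues of $Z$ such that
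\[
c\min\big(\|\chi_{\le j}\|,\|\chi_{>j}\|\big)\le\frac{\prod_{l=l_1}^{l_2}|a_l|}{\prod_{\varrho\in\mathcal S}|\varrho|}\le C.
\]
\end{lemma}

\begin{proof}
If some diagonal entry has modulus at least $\|Z\|/100$, take it as the pivot. Otherwise some off-diagonal entry has modulus at least $\|Z\|/3$, and we take the $2\times2$ diagonal block containing it. In both cases the pivot $\Pi$ satisfies $\|\Pi^{-1}\|\le C/\|Z\|$.

The Schur complement $Z'$ is tridiagonal on the remaining sites, and the restriction of $\chi$ is a null vector of it. Its new off-diagonal entry is, up to sign, the product of the entries it replaces divided by $\det\Pi$. Moreover, $Z$ is congruent to $\Pi\oplus Z'$ by a matrix of bounded condition number. So the singular values of $Z'$ are comparable with those of $Z$ after the largest one or two are removed.

Repeat this as long as sites remain on both sides of the cut between $j$ and $j+1$. At each stage, divide the modulus of the entry across the cut by the norm of the current matrix. This ratio is at most $1$ and is comparable with a quotient of the stated form. Let $q$ be the largest of these ratios.

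If some pivot straddles the cut, then $q\ge1/3$ and we are done. Otherwise, the values of $\chi$ on each pivot are bounded by $Cq$ plus $C$ times its values at the remaining sites on the same side. In the end one side has no sites left. Going backwards, $\chi$ has norm at most $Cq$ on that side.
\end{proof}

\end{document}
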